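# Two-sided cells and the a-function of an arbitrary Coxeter group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Lusztig's conjecture that a Coxeter group of finite rank has only finitely many two-sided Kazhdan–Lusztig cells (with equal parameters). If the group is irreducible and neither finite nor affine, we determine these cells: they are the level sets of Lusztig's $a$-function, and they are totally ordered. We also prove the sharp bound on the $a$-function conjectured by Xi and Lusztig, and we express $a(w)$ as the order of vanishing of an explicit finite sum.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite. We use the Hecke algebra with equal parameters. Put
$$N=\max\{\ell(w_I): I\subseteq S,\ W_I\text{ finite}\},$$
where $w_I$ is the longest element of $W_I$. Call $W$ *indefinite* if it is irreducible and neither finite nor affine.

Green [Gr] proposed to study the Kazhdan–Lusztig basis of an arbitrary $W$, without any classification of cells, through a Jones-type trace on the Temperley–Lieb quotient. In examples, this trace is computed by closing up diagrams. It does not exist in general (Section 6). We close up Soergel bimodules instead. This works for every $W$ and detects the cells themselves.

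We address two basic conjectures.

1. $W$ has finitely many two-sided cells. This is part of Lusztig's conjecture [Lu2, 13.12].
2. The $a$-function is bounded by $N$ (Xi [Xi, Question 1.13(iv)], Lusztig [Lu2, 13.4]).

**Previous results.** Lusztig proved both statements for affine Weyl groups [Lu1]. Beyond these, the first was known for special families, including complete Coxeter graphs (Xie [Xie]) and rank 3 (Gao–Xie [GX]). The second was known for right-angled groups (Belolipetsky), complete graphs (Xi), rank 3 (Zhou), and graphs with no label 3 (Li–Shi); see [CH, §1.1] for references. The best general result is that of Chen and Hu [CH]: the $a$-function is bounded. Their bound can exceed $N$. We use their theorem as an input.

**Theorem A.** *Every Coxeter group of finite rank has finitely many two-sided cells. If $W$ is indefinite, then for all $x,y\in W$,*
$$y\le_{LR}x\iff a(y)\ge a(x).$$
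*In particular, the two-sided cells of an indefinite $W$ are the nonempty level sets of $a$, and they are totally ordered.*

The hypothesis of the second assertion is needed: the symmetric group $S_6$ has two cells with $a=3$.

**Theorem B.** *For every Coxeter group of finite rank, $\max_{w\in W}a(w)=N$.*

Thus an indefinite group has at most $N+1$ two-sided cells.

Theorem A rests on a formula for $a$. Let $V$ be a real vector space of minimal dimension with linearly independent subsets $\{\alpha_s\}\subset V$ and $\{\alpha_s^\vee\}\subset V^*$ such that $\langle\alpha_s,\alpha_t^\vee\rangle=-2\cos(\pi/m_{st})$. The group $W$ acts faithfully on $V$, and so on $R=\mathrm{Sym}(V)=\bigoplus_kR_k$, where $R_k=\mathrm{Sym}^kV$. Call $\lambda\in V$ *dominant* if all $\langle\lambda,\alpha_s^\vee\rangle\ge0$, and *strictly dominant* if all are positive. Use the same terms in $V^*$. With $P_{x,w}$ the Kazhdan–Lusztig polynomials, put
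$$\sigma_w=\sum_{x\le w}(-1)^{\ell(x)}P_{x,w}(1)\,x\in\mathbb Z[W].$$

**Theorem C.** *Let $W$ have finite rank and let $w\in W$. Then $\sigma_w$ acts as zero on $R_k$ for $k<a(w)$, and has rank one on $R_{a(w)}$. If $\lambda\in V$ and $\mu\in V^*$ are strictly dominant, the polynomial $\sigma_w(\lambda^{a(w)})$ does not vanish at $\mu$.*

Fix $\rho\in V$ and $\rho^\vee\in V^*$ with $\langle\rho,\alpha_s^\vee\rangle=\langle\alpha_s,\rho^\vee\rangle=1$ for all $s$. Substituting $t=e^{-u}$ and expanding in $u$, Theorem C shows that **$a(w)$ is the order of vanishing at $t=1$ of**
$$F_w(t)=\sum_{x\le w}(-1)^{\ell(x)}P_{x,w}(1)\,t^{\langle\rho-x\rho,\rho^\vee\rangle}.$$
So $a(w)$, which is defined as a maximum over $W\times W$, is given by a finite computation. For example, for $w=s_2s_1s_3s_2$ in type $A_3$ we get $F_w=(1-t)^2(2-t^2+2t^3+3t^4+2t^5+t^6)$, and $a(w)=2$.

**Credit for ideas.** For finite Weyl groups, Theorem C belongs to Joseph's theory of Goldie rank polynomials [Jo] and Lusztig's theory of special representations. Elias and Williamson [EW2] applied relative hard Lefschetz to the tensor categories attached to cells. The proof of Theorem B uses folded paths as in [KM], and a midpoint argument modelled on the Bruhat–Tits fixed point theorem.

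**What is not proved.** Lusztig also conjectured that every two-sided cell meets a finite parabolic subgroup. For indefinite $W$, Theorem A reduces this to the statement that every value of $a$ is attained in such a subgroup, and Theorem B settles the largest value. We do not settle all intermediate values. For unequal parameters we obtain only the conditional Remark 5.3.

## 2. Quoted results

### Hecke algebras

The Hecke algebra over $\mathbb Z[v^{\pm1}]$ has the standard basis $T_w$, with $T_s^2=1+(v-v^{-1})T_s$, and the Kazhdan–Lusztig basis $C_w=\sum_xv^{\ell(x)-\ell(w)}P_{x,w}(v^2)T_x$. Write
$$T_xT_y=\sum_zf_{x,y,z}T_z,\qquad C_xC_y=\sum_zh_{x,y,z}C_z,\qquad a(z)=\max_{x,y}\deg h_{x,y,z}.$$
Each $h_{x,y,z}$ is invariant under $v\mapsto v^{-1}$. The preorder $\le_{LR}$ is generated by the relations $z\le_{LR}x$ and $z\le_{LR}y$ whenever $h_{x,y,z}\ne0$. Its equivalence classes are the two-sided cells.

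Let $\Delta(z)=\ell(z)-2\deg P_{1,z}$, let $n_z$ be the leading coefficient of $P_{1,z}$, and let $\mathcal D=\{z:a(z)=\Delta(z)\}$. Positivity [EW1] and boundedness [CH] imply Lusztig's properties P1–P15, by [Lu2, Chapter 15]. We use the following consequences.

* **(L1)** $a(z)\le\Delta(z)$. If $d\in\mathcal D$, then $d=d^{-1}$ and $n_d=1$.
* **(L2)** If $z\le_{LR}w$, then $a(z)\ge a(w)$, with equality only if $z\sim_{LR}w$.
* **(L3)** If $\deg h_{x,y,z}=a(z)$, then $a(x)=a(y)=a(z)$.
* **(L4)** For each $w$ there is exactly one $d=d_w\in\mathcal D$ with $\deg h_{w,w^{-1},d}=a(d)$. The leading coefficient of $h_{w,w^{-1},d}$ is $1$.
* **(L5)** We have $\deg h_{d_w,w,z}=a(z)$ if and only if $z=w$. Also $\deg h_{w,d_{w^{-1}},w}=a(w)$.

Recall also that $a(w_I)=\ell(w_I)$.

### Soergel bimodules

Grade $R$ so that $R_k$ has degree $2k$. Write $(i)$ for the grading shift and juxtaposition for $\otimes_R$. Let $B_w$ be the indecomposable self-dual Soergel bimodule, so $B_1=R$. The symbol $\mathrm{Hom}$ denotes bimodule maps of degree zero. For $f\in R$, let $m_f$ be the endomorphism $b\otimes b'\mapsto bf\otimes b'$ of a product $BB'$.

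The first three facts follow from [So] and [EW1].

* **(B1)** The multiplicity of $B_z(i)$ in $B_xB_y$ is the coefficient of $v^i$ in $h_{x,y,z}$. The space $\mathrm{Hom}(B_x,B_y)$ is $\mathbb R$ if $x=y$, and $0$ otherwise.
* **(B2)** The spaces $\mathrm{Hom}(R,B_z(i))$ and $\mathrm{Hom}(B_z(-i),R)$ vanish for $i<\Delta(z)$, and have dimension $n_z$ for $i=\Delta(z)$.
* **(B3)** Let $Q$ be the fraction field of $R$, and let $Q_x$ be $Q$ with right action $b\cdot f=x(f)b$. The functor $Q\otimes_R-$ is monoidal on Soergel bimodules, and $Q\otimes_RB_w\cong\bigoplus_xQ_x^{\oplus P_{x,w}(1)}$.
* **(B4)** *Relative hard Lefschetz* [EW2, Theorem 1.2]. Let $\lambda\in V$ be strictly dominant and $i\ge0$. Decompose $B_xB_y$ into indecomposables. The component of $m_{\lambda^i}$ from the sum of all summands of the form $B_z(i)$ to the sum of all summands of the form $B_z(-i)$ is an isomorphism of degree $2i$.
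* **(B5)** *Local hard Lefschetz* [Wi, Theorem 1.1]. Let $B^!$ and $B^*$ be the largest submodule and the largest quotient of $B_w$ on which the left and right actions of $R$ agree. Both are free over $R$. For strictly dominant $\mu\in V^*$, specialize $R\to\mathbb R[\zeta]$ by $\lambda\mapsto\langle\lambda,\mu\rangle\zeta$. Then the natural map $\mathbb R[\zeta]\otimes_RB^!\to\mathbb R[\zeta]\otimes_RB^*$ is injective. On its cokernel $K$, the map $\zeta^i:K^{-i-1}\to K^{i-1}$ is bijective for all $i\ge0$.

### Zariski density

Let $V_0\subseteq V$ be the span of the $\alpha_s$, with the Tits form $(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$. Let $U$ be the quotient of $V_0$ by the radical of this form.

* **(Z)** If $W$ is indefinite, then $\dim U\ge3$ and the image of $W$ is Zariski dense in the orthogonal group $O(U)$.

This is due to Benoist and de la Harpe [BH]. It includes the case of a degenerate Tits form; see also [Co].

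## 3. Proof of Theorem C

The first lemma says that closing up $B_w$ around a polynomial $f$ gives $\sigma_wf$.

**Lemma 3.1.** *For each $w\in W$ there are nonzero maps $\iota:R\to B_wB_{w^{-1}}$ and $\pi:B_wB_{w^{-1}}\to R$ of degree zero such that, for every $f\in R$, the composite $\pi\circ m_f\circ\iota$ is multiplication by $\sigma_wf$.*

*Proof.* For $s\in S$ we have $B_sB_s=R\otimes_{R^s}R\otimes_{R^s}R(2)$. The usual maps
$$\mathrm{cup}_s(1)=\tfrac12(\alpha_s\otimes1\otimes1+1\otimes1\otimes\alpha_s),\qquad \mathrm{cap}_s(f\otimes g\otimes h)=f\,\frac{g-sg}{\alpha_s}\,h$$
have degree zero and satisfy the zigzag identities. Directly,
$$\mathrm{cap}_s\circ m_f\circ\mathrm{cup}_s=f-sf.$$

Now tensor with $Q$, so that $B_s$ becomes $Q_1\oplus Q_s$. There are no nonzero maps $Q_x\to Q_y$ for $x\neq y$. Hence $\mathrm{cup}_s$ lands in $Q_1Q_1\oplus Q_sQ_s$, and $\mathrm{cap}_s$ kills the other two summands. The summands $Q_1Q_1$ and $Q_sQ_s$ contribute $f$ and $-sf$ respectively.

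Take a reduced word $w=s_1\cdots s_n$, and put $E=B_{s_1}\cdots B_{s_n}$ and $E'=B_{s_n}\cdots B_{s_1}$. Nesting the maps above gives $\mathrm{cup}:R\to EE'$ and $\mathrm{cap}:EE'\to R$. Over $Q$, the bimodules $E$ and $E'$ split into lines $L_e$ and $L'_e$ indexed by $e\in\{0,1\}^n$. Here $L_e\cong Q_{x_e}$, with $x_e=s_1^{e_1}\cdots s_n^{e_n}$.

By the previous paragraph, cup lands in $\bigoplus_eL_eL'_e$, and cap kills $L_eL'_{e'}$ for $e\ne e'$. The summand $L_eL'_e$ contributes $(-1)^{\ell(x_e)}x_ef$ to $\mathrm{cap}\circ m_f\circ\mathrm{cup}$. So if $\varphi$ is an endomorphism of $E$ with diagonal entries $\varphi_{ee}\in Q$, then
$$\mathrm{cap}\circ m_f\circ(\varphi\otimes1)\circ\mathrm{cup}=\sum_x(-1)^{\ell(x)}\Big(\sum_{e:\,x_e=x}\varphi_{ee}\Big)\,xf.$$
Let $\varphi$ be an idempotent of degree zero with image $B_w$. The inner sum is the trace of $\varphi$ on the $Q_x$-isotypic part, which is $P_{x,w}(1)$ by (B3). Thus the right side is $\sigma_wf$.

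By the zigzag identities, the equation $(\psi\otimes1)\circ\mathrm{cup}=(1\otimes\psi')\circ\mathrm{cup}$ defines an anti-isomorphism $\psi\mapsto\psi'$ from $\mathrm{End}(E)$ to $\mathrm{End}(E')$. So $\varphi'$ is a primitive idempotent. It is nonzero on the line $L'_{(1,\dots,1)}\cong Q_{w^{-1}}$, so its image is $B_{w^{-1}}$. Therefore
$$\iota=(\varphi\otimes1)\circ\mathrm{cup}=(\varphi\otimes\varphi')\circ\mathrm{cup}$$
lands in the summand $B_wB_{w^{-1}}$, which is stable under $m_f$. Let $\pi$ be the restriction of cap to this summand.

Finally, $\sigma_w$ acts nontrivially on $R$, because distinct automorphisms of $Q$ are linearly independent. Hence $\iota$ and $\pi$ are nonzero. ∎

For $x\in W$, let $\mathfrak a_x\subseteq R$ be the span of all composites $R\to B_z\to R$ of homogeneous bimodule maps, of any degrees, with $z\le_{LR}x$. It is a homogeneous ideal.

**Lemma 3.2.**

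1. *The ideal $\mathfrak a_x$ is $W$-stable and contains $\sigma_xR$.*
2. *If $k<a(x)$, then $\mathfrak a_x\cap R_k=0$. In particular $\sigma_xR_k=0$.*
3. *If $y\not\le_{LR}x$, then $\sigma_y$ annihilates $\mathfrak a_x\cap R_{a(y)}$.*

*Proof.* By (B2) and (L1),
$$\text{a nonzero composite }R\to B_u\to R\text{ lying in }R_k\text{ has }k\ge\Delta(u)\ge a(u).\tag{3.1}$$
Suppose that $f$ is a composite $R\to B_z\to R$. The endomorphism $m_f$ of $B_yB_{y^{-1}}$ then factors through $B_yB_zB_{y^{-1}}$. By Lemma 3.1 and (B1),
$$\sigma_yf\text{ is a sum of composites }R\to B_u\to R\text{ with }u\le_{LR}y\text{ and }u\le_{LR}z.\tag{3.2}$$

Taking $y=s\in S$ in (3.2) gives $(1-s)\mathfrak a_x\subseteq\mathfrak a_x$. Taking $y=x$ and $z=1$ gives $\sigma_xR\subseteq\mathfrak a_x$. This proves (1). Part (2) follows from (3.1) and (L2).

For (3), take $z\le_{LR}x$ and $f\in R_{a(y)}$ in (3.2). No $u$ occurring there lies in the cell of $y$, since otherwise $y\le_{LR}x$. So $a(u)>a(y)$ by (L2), and $\sigma_yf=0$ by (3.1). ∎

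Let $d\in\mathcal D$ and $a=a(d)$. By (B2) and (L1), there are nonzero maps $\eta:R\to B_d(a)$ and $\eta':B_d(-a)\to R$, each unique up to a scalar. Put $p_d=\eta'(\eta(1))\in R_a$.

**Lemma 3.3.** *If $\mu\in V^*$ is strictly dominant, then $p_d(\mu)\ne0$.*

*Proof.* We may assume $d\neq1$. Apply (B5) to $B_d$. Bimodule maps $R\to B_d$ correspond to elements of $B^!$, and bimodule maps $B_d\to R$ correspond to $R$-linear forms on $B^*$. So (B2) gives the following.

* The module $B^!$ vanishes in degrees below $a$, and $\eta(1)$ belongs to a homogeneous basis of it.
* The module $B^*$ has a homogeneous basis $g_0,\dots,g_r$ with $\deg g_0=-a$ and $\deg g_j<-a$ for $j\ge1$.

For degree reasons $\eta'(g_j)=0$ when $j\ge1$. We normalize $g_0$ so that $\eta'(g_0)=1$. The image of $\eta(1)$ in $\mathbb R[\zeta]\otimes_RB^*$ is then
$$p_d(\mu)\,\zeta^ag_0+\zeta^{a+1}g$$
for some $g$ of degree $-a-2$.

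Suppose $p_d(\mu)=0$. Then $\zeta^{a+1}g=0$ in $K$. Since $\zeta^{a+1}:K^{-a-2}\to K^a$ is injective, $g=0$ in $K$. As $B^!$ vanishes in negative degrees, $g=0$ already in $\mathbb R[\zeta]\otimes_RB^*$. So the basis element $\eta(1)$ maps to zero, contradicting the injectivity in (B5). ∎

*Proof of Theorem C.* The vanishing statement is Lemma 3.2(2). Put $a=a(w)$ and $d=d_w$. By (L3), $a(d)=a$. Decompose $B_wB_{w^{-1}}$ into indecomposables, and take $\iota,\pi$ from Lemma 3.1.

Suppose that $\iota$ has a nonzero component in a summand $B_z(i)$. By (B2), (L1) and (B1),
$$i\ge\Delta(z)\ge a(z)\ge i.$$
So $z\in\mathcal D$ and $i=a(z)$. By (L4), this summand is the unique copy of $B_d(a)$. As $\iota\ne0$, it is a nonzero multiple of $\eta$. In the same way, $\pi$ is a nonzero multiple of $\eta'$ on the unique copy of $B_d(-a)$, and is zero on the other summands.

For $f\in R_a$, the component of $m_f$ from $B_d(a)$ to $B_d(-a)$ is a degree zero endomorphism of $B_d$, hence a scalar $\kappa(f)$. After rescaling $p_d$, Lemma 3.1 gives
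$$\sigma_wf=\kappa(f)\,p_d\qquad(f\in R_a).$$
There are no degree zero maps between different $B_z$, so (B4) gives $\kappa(\lambda^a)\ne0$. Lemma 3.3 completes the proof. ∎

## 4. Proof of Theorem A

Suppose first that $W$ is indefinite. Put $\bar R=\mathrm{Sym}(U)$. Each $\bar R_k$ is a $W$-subquotient of $R_k$.

**Step 1.** *For every $w$, the element $\sigma_w$ annihilates $\bar R_k$ for $k<a(w)$, and does not annihilate $\bar R_{a(w)}$.*

The first assertion follows from Theorem C. For the second, consider the Gram matrix of the Tits form. It is indecomposable, its off-diagonal entries are nonpositive, and its least eigenvalue is negative. By Perron–Frobenius, this eigenvalue has an eigenvector $(c_s)$ with all $c_s>0$. Hence
$$\lambda=-\sum_sc_s\alpha_s\qquad\text{and}\qquad\mu=-\sum_sc_s\alpha_s^\vee$$
are strictly dominant. Moreover $\lambda\in V_0$, and $\mu$ vanishes on the radical of $V_0$. By Theorem C, the polynomial $\sigma_w(\lambda^{a(w)})\in\mathrm{Sym}(V_0)$ is nonzero at $\mu$. So its image in $\bar R$ is nonzero.

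Let $q\in\bar R_2$ be the nondegenerate quadric fixed by $O(U)$. Recall the classical decomposition
$$\bar R_k=\mathcal H_k\oplus q\bar R_{k-2},$$
where the space $\mathcal H_k$ of harmonic polynomials is an irreducible $O(U)$-module. By (Z), it is an irreducible $W$-module. Since $\dim U\ge3$, the ring $\bar R/(q)$ is a domain.

Fix $x\in W$, and let $\mathfrak b$ be the image of $\mathfrak a_x\cap\mathrm{Sym}(V_0)$ in $\bar R$. By Lemma 3.2(1), it is a $W$-stable homogeneous ideal containing $\sigma_x\bar R$.

**Step 2.** *For every $k\ge a(x)$ we have $\bar R_k=\mathfrak b_k+q\bar R_{k-2}$.*

Since $q$ is $W$-invariant, Step 1 shows that $\sigma_x$ kills $q\bar R_{a(x)-2}$ but not $\bar R_{a(x)}$. So $\sigma_x\mathcal H_{a(x)}$ is a nonzero subspace of $\mathfrak b\cap\mathcal H_{a(x)}$. The image of $\mathfrak b$ in the domain $\bar R/(q)$ is therefore nonzero in degree $a(x)$, and hence in every degree $k\ge a(x)$. The degree $k$ part of $\bar R/(q)$ is the irreducible $W$-module $\mathcal H_k$. This proves Step 2.

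**Step 3.** Let $k=a(y)\ge a(x)$, and suppose that $y\not\le_{LR}x$. Then $\sigma_y$ kills $\mathfrak b_k$ by Lemma 3.2(3), and it kills $q\bar R_{k-2}$ by Step 1. By Step 2 it kills $\bar R_k$, contradicting Step 1. Hence $a(y)\ge a(x)$ implies $y\le_{LR}x$. The converse is (L2).

Since $a$ is bounded, an indefinite group has finitely many two-sided cells. The same holds for finite groups, and for affine Weyl groups by [Lu1, II]. The two-sided cells of a direct product are the products of two-sided cells of the factors. Theorem A follows. ∎

## 5. Proof of Theorem B

This section is independent of Sections 3 and 4.

Write $[x,y;z]=\deg f_{x,y,z}$, with $\deg0=-\infty$. Each $f_{x,y,z}$ is a polynomial in $v-v^{-1}$ with nonnegative coefficients. So leading terms never cancel in a sum of products of the $f_{x,y,z}$. By [CH], the number $M=\max_{x,y,z}[x,y;z]$ is finite.

The transition matrices between the bases $T_w$ and $C_w$ are the identity modulo $v^{-1}\mathbb Z[v^{-1}]$. Hence $\deg h_{x,y,z}\le M$, and $v^M$ has the same coefficient in $h_{x,y,z}$ as in $f_{x,y,z}$. So $M=\max_wa(w)\ge N$, and we must prove $M\le N$.

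Put $\Omega=\{w:a(w)=M\}$. From (L3) and (L5) we obtain:

* **(T1)** If $[x,u;z]=M$, then $u\in\Omega$.
* **(T2)** Let $y\in\Omega$, $d=d_{y^{-1}}$ and $d'=d_y$. Then $[y,d;y]=M$. Moreover $[d',y;z]=M$ if and only if $z=y$.

We will find $y\in\Omega$ for which $d$ lies in a finite parabolic subgroup.

**Lemma 5.1.** *Let $y\in\Omega$, and write $d=d_{y^{-1}}=z_1z_2$ with $\ell(d)=\ell(z_1)+\ell(z_2)$. There is $u\in\Omega$ with $f_{y,z_1,u}\ne0$ and $f_{u,z_2,y}\ne0$.*

*Proof.* Since $T_d=T_{z_1}T_{z_2}$ and $[y,d;y]=M$, the set
$$\Gamma=\{u:[y,z_1;u]+[u,z_2;y]=M\}$$
is nonempty. Choose $u\in\Gamma$ with $k=[u,z_2;y]$ maximal. Put $d'=d_y$.

By (T2), the coefficient of $T_y$ in $T_{d'}(T_uT_{z_2})$ has degree at least $k+M$. By associativity, there is $u'$ such that $e=[d',u;u']$ and $k'=[u',z_2;y]$ satisfy
$$e+k'\ge k+M.\tag{5.1}$$
The coefficient of $T_{u'}$ in $T_{d'}(T_yT_{z_1})$ has degree at least $(M-k)+e$. By associativity again, there is $y'$ with
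$$[d',y;y']+[y',z_1;u']\ge M-k+e.$$
Adding $k'$ and using (5.1) gives
$$[d',y;y']+\big([y',z_1;u']+[u',z_2;y]\big)\ge2M.$$
The first term is at most $M$. The term in parentheses is at most $[y',d;y]\le M$. So both equal $M$. By (T2), $y'=y$, and therefore $u'\in\Gamma$.

The choice of $u$ now gives $k'\le k$. By (5.1), $e=M$. Hence $u\in\Omega$ by (T1). ∎

Define an affine function on $V$ by $D(\lambda)=\langle\rho-\lambda,\rho^\vee\rangle$. If $\lambda$ is dominant, then $\lambda-w\lambda$ is a nonnegative combination of simple roots. So for dominant $\lambda$,
$$D(w\lambda)\ge D(\lambda),\quad\text{with equality only if }w\lambda=\lambda.\tag{5.2}$$

**Lemma 5.2.** *Let $\lambda$ be dominant and $d\in W$. There is a factorization $d=z_1z_2$, with $\ell(d)=\ell(z_1)+\ell(z_2)$, such that:*

1. *$\lambda'=\frac12(z_1^{-1}\lambda+z_2\lambda)$ is dominant;*
2. *if $f_{y,z_1,u}\ne0$ and $f_{u,z_2,y}\ne0$, then $D(u\lambda')\le D(y\lambda)$.*

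*Proof.* Put $\theta=d\lambda-\lambda$ and $\nu(t)=\lambda+t\theta$ for $0\le t\le1$. We claim that there are a reduced word $d=s_1\cdots s_n$ and times $0=t_0\le t_1\le\dots\le t_{n+1}=1$ with the following properties, where $x_i=s_1\cdots s_i$:

* $x_i^{-1}\nu(t)$ is dominant for $t\in[t_i,t_{i+1}]$;
* $s_i$ fixes $x_{i-1}^{-1}\nu(t_i)$.

We prove this by induction on $\ell(d)$, for any segment from a dominant point to the image under $d$ of a dominant point. The case $d=1$ is clear. In general, $\langle\nu(t),\alpha_s^\vee\rangle$ is nonnegative throughout if $sd>d$. If $sd<d$, it is nonnegative at the start and nonpositive at the end. Let $t_1$ be the first time at which it vanishes for some $s=s_1$ with $s_1d<d$. Then $\nu$ is dominant up to time $t_1$. Applying induction to $s_1d$ and the segment $s_1\nu|_{[t_1,1]}$ proves the claim.

Choose $j$ with $\frac12\in[t_j,t_{j+1}]$, and put $z_1=x_j$ and $z_2=x_j^{-1}d$. Then $\lambda'=x_j^{-1}\nu(\frac12)$ is dominant.

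Now assume the hypotheses of (2). Multiplying by one $T_{s_i}$ at a time, we find $u_0,\dots,u_n$ with $u_0=u_n=y$ and $u_j=u$, such that at each step either
$$u_i=u_{i-1}s_i,\qquad\text{or}\qquad u_i=u_{i-1}>u_{i-1}s_i.$$
Define $\gamma(t)=u_ix_i^{-1}\nu(t)$ for $t\in[t_i,t_{i+1}]$. This path is continuous, because $s_i$ fixes $x_{i-1}^{-1}\nu(t_i)$. It satisfies $\gamma(0)=\gamma(1)=y\lambda$ and $\gamma(\frac12)=u\lambda'$.

Its successive velocities are $\theta_i=u_ix_i^{-1}\theta$. At a step of the first kind, $\theta_i=\theta_{i-1}$. At a step of the second kind,
$$\theta_i-\theta_{i-1}=-\langle x_{i-1}^{-1}\theta,\alpha_{s_i}^\vee\rangle\,u_{i-1}\alpha_{s_i}.$$
Here $u_{i-1}\alpha_{s_i}$ is a negative root. Since the word is reduced and $\lambda$ is dominant,
$$\langle x_{i-1}^{-1}d\lambda,\alpha_{s_i}^\vee\rangle\le0\le\langle x_{i-1}^{-1}\lambda,\alpha_{s_i}^\vee\rangle.$$
So $\theta_i-\theta_{i-1}$ is a nonnegative multiple of a negative root. The slopes of $D\circ\gamma$ are therefore nondecreasing. Thus $D\circ\gamma$ is convex, which gives (2). ∎

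*Proof of Theorem B.* Let $\Pi$ be the closed convex hull of $W\rho$. For $x\in W$, the vector $\rho-x\rho$ is a sum of $\ell(x)$ positive roots. A positive root $\beta=\sum b_s\alpha_s$ has $\sum b_s\ge1$, because $1=(\beta,\beta)\le(\sum b_s)^2$. Hence $D(x\rho)\ge\ell(x)$, and so $D(x\rho)+D(wx\rho)\ge\ell(w)$. As $D$ is affine,
$$\ell(w)\le D(\lambda)+D(w\lambda)\qquad(\lambda\in\Pi,\ w\in W).\tag{5.3}$$

Fix $y_0\in\Omega$, put $c=D(y_0\rho)$, and consider
$$Z=\{(y,\lambda):y\in\Omega,\ \lambda\in\Pi\text{ dominant},\ D(y\lambda)\le c\}.$$
This set contains $(y_0,\rho)$. For $(y,\lambda)\in Z$, we have $D(\lambda)\le c$ by (5.2), and $\ell(y)\le2c$ by (5.3). Also $\rho-\lambda$ is a nonnegative combination of simple roots with coefficient sum at most $c$. So $Z$ is compact. Choose $(y,\lambda)\in Z$ with $D(\lambda)$ maximal.

Let $d=d_{y^{-1}}$. Take $z_1,z_2,\lambda'$ from Lemma 5.2, and then $u\in\Omega$ from Lemma 5.1. Since $\Pi$ is convex and $W$-stable, $\lambda'\in\Pi$. By Lemma 5.2, $(u,\lambda')\in Z$. Therefore
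$$D(\lambda)\ge D(\lambda')=\tfrac12\big(D(z_1^{-1}\lambda)+D(z_2\lambda)\big).$$
By (5.2), both $z_1$ and $z_2$ fix $\lambda$. So $d$ fixes $\lambda$.

The stabilizer of the dominant vector $\lambda$ is a standard parabolic subgroup $W_I$, and it is finite by (5.3). Multiplication by $T_s$ raises degrees by at most one, so
$$M=[y,d;y]\le\ell(d)\le\ell(w_I)\le N.\qquad∎$$

**Remark 5.3.** The theorem of [CH] holds for every positive weight function $L$. The only further input from cell theory used above is (T1) and (T2), which follow from P1–P15. So the same proof gives $\deg f_{x,y,z}\le\max_IL(w_I)$, the maximum being over finite $W_I$, for every positive $L$ satisfying P1–P15. Thus P1–P15 imply [Lu2, Conjecture 13.4].

## 6. The Temperley–Lieb quotient

One theme of [Gr] is whether the set $W_c$ of fully commutative elements is a union of two-sided cells. Theorem A gives a general obstruction.

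**Corollary 6.1.** *Let $W$ be indefinite. Suppose that its graph has an edge with finite label $m\ge3$, and that $S$ contains $m$ pairwise commuting elements. Then $W_c$ is not a union of two-sided cells.*

*Proof.* The product of the commuting generators lies in $W_c$, and the longest element of the dihedral subgroup does not. Both have $a$-value $m$, so they lie in the same cell. ∎

This applies, for instance, to the extended series $H_n$ for $n\ge5$ and $F_n$ for $n\ge6$.

Finally we settle Green's trace conjecture. The algebra $TL$ is the quotient of the Hecke algebra by the ideal generated by the $C_{w_{\{s,t\}}}$ with $3\le m_{st}<\infty$. The images of the $T_w$ with $w\in W_c$ form a basis. Let $\mathcal L$ be their $\mathbb Z[v^{-1}]$-span. Green's *Property B* asks for a symmetric bilinear form on $TL$ such that left multiplication by each $T_s$ is self-adjoint, and this basis is orthonormal modulo $v^{-1}\mathbb Z[v^{-1}]$. He conjectured that it holds for every $W$ [Gr, §2].

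**Proposition 6.2.** *Property B fails for the simply laced graph with vertices $r_1,\dots,r_7,u,u',s$, in which each $r_i$ is joined to $u$ and $u'$, and $s$ is joined to $u$.*

*Proof.* Put $\delta=v+v^{-1}$, and $b_x=T_x+v^{-1}$ for each vertex $x$. In $TL$ we have $b_x^2=\delta b_x$. For adjacent $x,y$ we have $b_xb_yb_x=b_x$, and hence $b_xT_yb_x=-v^{-2}b_x$. Let
$$b=b_{r_1}\cdots b_{r_7},\qquad X=b\,T_uT_{u'}\,b_s\,b,\qquad Y=b\,b_s.$$
Expand $X$ into words in the $T_x$. In each word, any two equal letters are separated by both $u$ and $u'$, which are adjacent to them. So each word is reduced and fully commutative, and $X\in\mathcal L$. Also $Y\in T_{r_1\cdots r_7s}+v^{-1}\mathcal L$.

The relations give
$$b_sX=-v^{-2}\,b\,T_{u'}\,b\,b_s=v^{-4}\delta^6\,Y.$$
If the form existed, then $\langle b_sX,b_sX\rangle=\delta\langle X,b_sX\rangle$, and so
$$v^{-4}\delta^5\langle Y,Y\rangle=\langle X,Y\rangle.$$
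The left side has degree $1$ and the right side has degree at most $0$, a contradiction. ∎
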